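\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\br}[1]{\langle #1 \rangle}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\eps}{\epsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Increasing resolution for the inverse medium problem]{Increasing resolution and instability for the nonlinear inverse medium problem}
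\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of the refractive index $m$ in $(\Delta+\kappa^2m)u=0$ from the scattering matrix at one large frequency $\kappa$. We prove stability estimates for this nonlinear problem with constants independent of $\kappa$ when the rays have no conjugate points in the scatterer, and in dimensions $n\ge3$ also under the Herglotz condition. Without conjugate points the problem is Lipschitz stable up to the diffraction limit $2\kappa\sqrt{m(x)}$, and this limit is optimal. The geometric assumptions cannot be dropped. In the plane, conjugate points destroy the Lipschitz estimate, and for trapping media the stability constant can be forced to grow exponentially. This confirms, for scattering data, two predictions of Nagayasu, Uhlmann and Wang. The proofs use a commutator argument that rules out cycle skipping, the Hadamard parametrix, and the coarea computation of Kow, Salo and Zou.
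\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Inverse scattering at a fixed frequency is severely ill-posed, and in general only logarithmic stability is possible \cite{Man01,KRS21}. In practice one nevertheless expects to recover a medium reliably down to half a wavelength. The theory of \emph{increasing stability}, which goes back to Isakov \cite{HI04,Isa11}, aims to justify this expectation.

Most of the theory concerns the equation $(\Delta+\kappa^2+q)u=0$ with a potential $q$; see for example \cite{Isa11,IN12,ABDG13,INUW14}. Kow, Salo and Zou \cite{KSZ24} described the phenomenon as \emph{increasing resolution}. They showed that the linearization of the scattering matrix at $q=0$ has a stable region of about $\kappa^n$ singular values, followed by an unstable region. Liimatainen, Salo and Trad \cite{LST26} proved a nonlinear Lipschitz estimate for potentials whose difference has bandwidth $\lesssim\kappa^{2/n}$. Potentials on known manifolds are treated in \cite{UW24,MSS24}. In all these works the unknown is a lower order term, and the rays are known in advance.

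In acoustics, optics and seismology the unknown is the refractive index $m$ in
\begin{equation}\label{eq:helm}
(\Delta+\kappa^2m(x))u=0 .
\end{equation}
It bends the rays and shifts the phase by a multiple of $\kappa$, so the problem becomes more nonlinear as $\kappa$ grows. For $n\ge3$ and $s>n/2+1$, Nagayasu, Uhlmann and Wang \cite{NUW13} proved under an $H^s$ bound that
\begin{equation}\label{eq:NUW}
\norm{m_1-m_2}_{H^{-s}}\le C\kappa^{-2}e^{C\kappa^2}\delta+C\big(\kappa^2+\log(1/\delta)\big)^{-(2s-n)},
\end{equation}
where $\delta$ is the distance between the Dirichlet-to-Neumann maps. This is informative only for exponentially small noise. In \cite[Remark~1.2]{NUW13} they predicted that the constant does not grow exponentially for simple sound speeds, and that it does in general, because of trapped rays.

The closest recent result is due to Ceki\'c, Krupchyk, Sahoo and Uhlmann \cite{CKSU26}. For nontrapping Riemannian metrics, they show that if the Dirichlet-to-Neumann maps are close at one large frequency, then the lens data differ by $O(\kappa^{-1/2})$. This bound does not improve with the accuracy of the data, and they state that a H\"older estimate is expected. Uniqueness in the semiclassical limit is studied by Nicoleau \cite{Nic26}.

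In this article we prove both predictions of \cite{NUW13} for scattering data. For simple media we also determine the exact resolution of the nonlinear problem.

\subsection{Nonlinear inverse medium scattering}

Let $n\ge2$. A \emph{refractive index} is a positive function $m\in C^2(\mR^n)$ with $m=1$ outside the unit ball $B_1$. Let $G_m$ be the outgoing inverse of $-\Delta-\kappa^2m$. The subscript $0$ will refer to the medium $m\equiv1$. A density $f\in L^2(\mS^{n-1})$ gives an incident Herglotz wave and a total wave,
\[
W_0f(x)=\Big(\frac{\kappa}{2\pi}\Big)^{\frac{n-1}{2}}\int_{\mS^{n-1}}e^{i\kappa x\cdot\omega}f(\omega)\,d\omega,\qquad W_mf=W_0f+\kappa^2G_m(m-1)W_0f .
\]
The measurement is the \emph{scattering matrix}
\[
S_\kappa(m)=\Id+\tfrac{i\kappa}{2}\,W_0^*(m-1)W_m .
\]
It is unitary on $L^2(\mS^{n-1})$, and $S_\kappa(m)-\Id$ is a multiple of the far-field operator. We write $\norm{\cdot}$ for the operator norm and $\norm{\cdot}_{\HS}$ for the Hilbert--Schmidt norm. For two indices $m_1,m_2$ we abbreviate $S_j=S_\kappa(m_j)$, $W_j=W_{m_j}$ and so on.

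The \emph{rays} are the geodesics of the metric $m\,dx^2$, and $m$ is \emph{nontrapping} if every ray escapes to infinity. We consider two geometric conditions.
\begin{itemize}
\item[(S)] The index is \emph{simple}: it is nontrapping, and no ray has a pair of conjugate points in $\ol B_1$.
\item[(H)] We have $n\ge3$, and the \emph{Herglotz condition} $2m+x\cdot\nabla m>0$ holds.
\end{itemize}
Condition (H) implies nontrapping. It allows caustics and arbitrarily large contrast, and it does not require radial symmetry.

A set $\cM$ of nontrapping indices is called \emph{$s$-admissible} if $\{m-1:m\in\cM\}$ is bounded in $H^s(\mR^n)$ and closed in $L^2(\mR^n)$. An example is the set of indices that satisfy $\norm{m-1}_{H^s}\le M$ and lie in a small closed $C^2$ neighbourhood of a simple index. These sets do not depend on $\kappa$, so they are far outside the range of the Born approximation.

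\begin{theorem}\label{thm:1}
Let $\cM$ be $s$-admissible for every $s$. Suppose that all its elements satisfy {\rm(S)}, or that all satisfy {\rm(H)}. For every $N\ge1$ there is $C>0$ such that
\begin{equation}\label{eq:thm1}
\norm{m_1-m_2}_{C^N}\le C\norm{S_1-S_2}+C\kappa^{-N}\qquad\text{for all $m_1,m_2\in\cM$ and $\kappa\ge1$.}
\end{equation}
If $\norm{S_1-S_2}\le1/2$, the first term on the right may be multiplied by $\kappa^{-1+1/N}$.
\end{theorem}

Our main result removes the error term for simple media, up to the diffraction limit. We measure the mean frequency of a function $h$, relative to the local wave speed, by
\[
\nu_m(h)=\bigg(\frac{\int|\nabla h|^2\,dx}{\int m|h|^2\,dx}\bigg)^{1/2}.
\]
The value $\nu_m(h)=2\kappa$ corresponds to oscillations whose period is half of the local wavelength. A bound on a similar quotient is assumed in \cite{MSS24}.

\begin{theorem}\label{thm:2}
There is $s_0=s_0(n)$ with the following property. Let $s\ge s_0$, let $\cM$ be an $s$-admissible set of simple indices, and let $0<\eps<1$. There are $C,\kappa_0>0$ such that if $\kappa\ge\kappa_0$ and $m_1,m_2\in\cM$ satisfy
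\begin{equation}\label{eq:hyp}
\norm{S_1-S_2}\le\tfrac12,\qquad \nu_{m_1}(m_1-m_2)\le(2-\eps)\kappa,
\end{equation}
then
\begin{equation}\label{eq:lip}
\norm{m_1-m_2}_{H^{-1/2}}\le C\min\Big\{\kappa^{-1}\norm{S_1-S_2},\ \kappa^{-\frac{n+1}{2}}\norm{S_1-S_2}_{\HS}\Big\}.
\end{equation}
Without assuming \eqref{eq:hyp}, one has
\begin{equation}\label{eq:incr}
\norm{m_1-m_2}_{L^2}\le C\norm{S_1-S_2}+C\kappa^{-s}\qquad\text{for all $m_1,m_2\in\cM$ and $\kappa\ge1$.}
\end{equation}
\end{theorem}

Both media are unknown, and they are not assumed to be close to each other.

\begin{remark}
Suppose that the Dirichlet-to-Neumann maps $\Lambda_j$ of \eqref{eq:helm} are defined on a smooth bounded domain containing $B_1$. Green's formula and \eqref{eq:ident}--\eqref{eq:res} below give $\norm{S_1-S_2}\le C\kappa\norm{\Lambda_1-\Lambda_2}_{H^{1/2}\to H^{-1/2}}$. Hence \eqref{eq:thm1} and \eqref{eq:incr} hold for the data of \cite{NUW13}, with the data term $C\kappa\delta$.
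\end{remark}

\subsection{Optimality and instability}

Let $H^r_{\ol B_1}$ consist of the elements of $H^r(\mR^n)$ supported in $\ol B_1$. Up to normalization and a unitary factor, the derivative of $S_\kappa$ at $m$ is
\[
F_\kappa:H^{-1/2}_{\ol B_1}\to\HS(L^2(\mS^{n-1})),\qquad F_\kappa h=\kappa^{-\frac{n-1}{2}}W_m^*hW_m .
\]
For $m\equiv1$ this is a constant multiple of the operator in \cite[Theorem~1.3]{KSZ24}. The size of its stable region is the phase space volume
\[
\cD_\kappa=\Big(\frac{\kappa}{\pi}\Big)^n|B_1|\int_{B_1}m^{n/2}\,dx .
\]
Constants implied by $\lesssim$, $\gtrsim$ and $\sim$ never depend on $\kappa$.

\begin{theorem}\label{thm:3}
Let $m$ be smooth and simple, and let $0<\eps<1$. For large $\kappa$ the singular values of $F_\kappa$ satisfy
\begin{subequations}
\begin{align}
&\sigma_j(F_\kappa)\gtrsim1 &&\text{for } j\le(1-\eps)\cD_\kappa,\label{eq:sv1}\\
&\sigma_j(F_\kappa)=O(\kappa^{-\infty}) &&\text{for } j\ge(1+\eps)\cD_\kappa.\label{eq:sv2}
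\end{align}
\end{subequations}
Moreover, if $\cM$ contains an $H^s$ neighbourhood of $m$, then in Theorem~\ref{thm:2} the number $2-\eps$ cannot be replaced by $2+\eps$, and the powers of $\kappa$ in \eqref{eq:lip} and the term $\kappa^{-s}$ in \eqref{eq:incr} cannot be improved.
\end{theorem}

The last theorem shows what happens without the geometric conditions.

\begin{theorem}\label{thm:4}
{\rm(a)} Let $n=2$ and $s>4$. Let $m$ be smooth and nontrapping, and suppose that some ray has a pair of conjugate points in $B_1$. Then both \eqref{eq:lip} and \eqref{eq:incr} fail in every $H^s$ neighbourhood of $m$, even if $2-\eps$ in \eqref{eq:hyp} is replaced by an arbitrarily small positive constant.

{\rm(b)} Let $n\ge2$. For all large $\kappa$ there are radial indices $m_1,m_2$, bounded from below and bounded in every $C^N$ uniformly in $\kappa$, such that
\[
\norm{S_1-S_2}\le e^{-c\kappa},\qquad\norm{m_1-m_2}_{H^{-N}}\ge c_N\kappa^{-2}\quad\text{for every $N$,}
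\]
where $c,c_N>0$ do not depend on $\kappa$.
\end{theorem}

Thus, near a smooth nontrapping medium in the plane, the absence of conjugate points in $\ol B_1$ is sufficient for the conclusions of Theorem~\ref{thm:2}, and their absence in $B_1$ is necessary. By part (b), an estimate for general media with error term $o(\kappa^{-2})$, as in \eqref{eq:NUW}, must have a constant $\gtrsim e^{c\kappa}$ in front of $\norm{S_1-S_2}$.

We do not obtain the sharp resolution under (H), and we do not close the gap between $e^{c\kappa}$ and $e^{C\kappa^2}$ for general media. The constants in Theorems~\ref{thm:1} and~\ref{thm:2} come partly from compactness arguments and are not explicit.

\subsection{Methods}

Let $h=m_1-m_2$. The identity $S_2^*S_1=\Id+\frac{i\kappa}2W_2^*hW_1$ is close to a linear relation only when $h$ is much smaller than $1/\kappa$. For larger $h$ the travel times enter the data modulo $2\pi/\kappa$, an effect known as cycle skipping. We reach the linear regime in three steps.

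First, a commutator argument shows that if $\norm{S_1-S_2}\le1/2$, then the scattering relations of the two media differ by little more than $1/\kappa$. It is essential to get below the width $\kappa^{-1/2}$ of a Gaussian beam, since the error in the linearized phase has size $\kappa h^2$. Second, we approximate $S_2^*S_1$ by $e^{iA}$, where $A$ quantizes $\kappa/2$ times the ray transform of $h$. The spectrum of $A$ almost fills an interval containing $0$, so the phase cannot have wrapped around. This gives \eqref{eq:lip} with an error $\kappa^{-3/2}$. Third, if that error dominates, then $h$ is small enough for the exact identity to be used.

For the last two steps we compute the Hilbert--Schmidt norm of $W_2^*hW_1$ from the Hadamard parametrix. In normal coordinates the coarea formula of \cite{KSZ24} applies. It shows that below the diffraction limit the normal operator is elliptic of order $-1$, uniformly in $\kappa$.

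Several ingredients are known. The high frequency structure of the scattering matrix goes back to \cite{Vai77}; see also \cite{Ale05}. In the time domain, the fact that nearby data force the same scattering relation is due to Bao and Zhang \cite{BZ14}, and pseudodifferential normal operators appear in the work of Beylkin \cite{Bey85}. We absorb quadratic errors by interpolation as Stefanov and Uhlmann do in \cite{SU04}, and we rely on the uniqueness theorems for the ray problem in \cite{Muk77,Muk81,UV16,SUV16}. Theorem~\ref{thm:4}(a) is a finite frequency version of the cancellation of singularities found in \cite{MSU15}. Part (b) uses the double commutation method \cite{GT96}, and avoids resonances by averaging, in the spirit of \cite{LSW21}.

\subsection{Organization}

Section~\ref{sec:S} relates the scattering matrix to the rays. Theorem~\ref{thm:1} is proved in Section~\ref{sec:rays} and Theorem~\ref{thm:2} in Section~\ref{sec:stable}. Section~\ref{sec:unstable} contains the proofs of Theorems~\ref{thm:3} and~\ref{thm:4}.

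\section{Scattering matrix at high frequency}\label{sec:S}

Fix an $s$-admissible set $\cM$. It is compact in $C^j$ for $j<s-n/2$. All constants are uniform over $\cM$, and $\kappa$ is large. Nontrapping is an open condition. Hence the segments joining sufficiently close elements of $\cM$ lie in a larger admissible set, to which this section also applies.

Each use of pseudodifferential calculus or stationary phase in Sections~\ref{sec:S}--\ref{sec:stable} involves a number of derivatives that depends only on $n$. We write $k$ for an integer of this kind, which may increase from line to line, and we choose $s_0$ last. For given $j$ and $\mu<1$, interpolation shows that if $s$ is large, then
\begin{equation}\label{eq:interp}
\norm{m_1-m_2}_{C^j}\lesssim\norm{m_1-m_2}_{H^{-1/2}}^{\mu},\qquad m_1,m_2\in\cM .
\end{equation}

\subsection{Basic identities and bounds}

The formula $G_0-G_0^*=\frac{i}{2\kappa}W_0W_0^*$ and the resolvent identity give $W_m=W_0+\kappa^2G_0(m-1)W_m$ and the standard identities
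\begin{equation}\label{eq:ident}
\begin{gathered}
G_m-G_m^*=\tfrac{i}{2\kappa}W_mW_m^*,\qquad W_1-W_2=\kappa^2G_1(m_1-m_2)W_2,\\
S_2^*S_1=\Id+\tfrac{i\kappa}{2}W_2^*(m_1-m_2)W_1 .
\end{gathered}
\end{equation}
For each fixed $R$ we have
\begin{equation}\label{eq:res}
\norm{G_m}_{L^2(B_R)\to L^2(B_R)}\lesssim\kappa^{-1},\qquad\norm{W_m}_{L^2(\mS^{n-1})\to L^2(B_R)}\lesssim1 .
\end{equation}
The first bound is the nontrapping resolvent estimate. By \cite{GSW20} it is uniform under small $C^{2,\alpha}$ perturbations of the coefficients, and hence uniform on $\cM$. For $W_0$ the second bound is the Agmon--H\"ormander estimate \cite{AH76}. In general it follows from $W_m=(1-\chi)W_0-G_m[\Delta,\chi]W_0$, where $\chi\in C_c^\infty$ equals $1$ near $\ol B_1$.

Let $\Pi$ be the projection onto the spherical harmonics of degree at most $10\kappa$. Its rank is $\lesssim\kappa^{n-1}$. The Jacobi--Anger expansion and the bound $|J_\nu(t)|\le(et/2\nu)^\nu$ show that $W_0(\Id-\Pi)$, as a map into $L^2(B_1)$, has Hilbert--Schmidt norm $O(e^{-2\kappa})$. By \eqref{eq:res}, passing to $W_m$ costs a factor $\kappa$. Elliptic estimates on balls of radius $1/\kappa$ give $\norm{W_m}_{L^2\to L^\infty(B_1)}\lesssim\kappa^{n/2}$. Therefore
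\begin{equation}\label{eq:tail}
\norm{W_2^*hW_1(\Id-\Pi)}_{\HS}\lesssim e^{-\kappa}\norm{h}_{L^2},\qquad h\in L^2(B_1).
\end{equation}

\subsection{Rays and their quantization}

We regard rays as integral curves of the Hamilton field $H_p$ of $p=\frac12(|\xi|^2-m(x))$ on $\Sigma=\{p=0\}$. Let $Z=\{(\omega,y):\omega\in\mS^{n-1},\ y\perp\omega\}\subset\mR^{2n}$ be the space of oriented lines. For $z=(\omega,y)$ let $\gamma_z$ be the ray with $\gamma_z(t)=(y+t\omega,\omega)$ for $t\le-1$. Since $m$ is nontrapping, $(z,t)\mapsto\gamma_z(t)$ is a diffeomorphism $Z\times\mR\to\Sigma$.

The \emph{scattering relation} $\alpha_m:Z\to Z$ maps $z$ to the line along which $\gamma_z$ escapes. It is the identity for $|y|\ge1$. The \emph{ray transform} is
\[
I_ma(z)=\int_{\mR}a(\gamma_z(t))\,dt .
\]
If $h=h(x)$, then $I_mh$ is the geodesic X-ray transform of $h/m$ for the metric $m\,dx^2$.

We identify $(\omega,y)\in Z$ with $(\omega,-y)\in T^*\mS^{n-1}$. Let $\Op$ be a semiclassical quantization on the sphere, with small parameter $1/\kappa$, which maps real symbols to self-adjoint operators \cite{Zwo12}. Real symbols supported in a fixed compact set satisfy
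\begin{equation}\label{eq:Op}
\begin{gathered}
\norm{\Op(f)}\le\norm{f}_{L^\infty}+C\kappa^{-1/2}\norm{f}_{C^k},\\
\dist\big(f(z),\spec\Op(f)\big)\lesssim\kappa^{-1/2}\norm{f}_{C^k}\quad\text{for all $z\in Z$},\\
\norm{[\Op(f),\Op(g)]}\lesssim\kappa^{-1}\norm{f}_{C^k}\norm{g}_{C^k}.
\end{gathered}
\end{equation}
These follow from the sharp G\aa rding inequality, from testing on a coherent state at $z$, and from the composition formula. On $\mR^n$ we write $\hat a=a(x,D/\kappa)\chi$, where $\chi\in C_c^\infty$ equals $1$ on a large fixed ball.

The next lemma is a form of Egorov's theorem. We give a direct proof, which shows that it is uniform in $m$.

\begin{lemma}\label{lem:egorov}
Let $a$ be supported in a fixed compact subset of $T^*\mR^n$, or let $a=a(x)$ be supported in $\ol B_1$. Let $b$ be supported in a fixed compact subset of $Z$. Then, in operator norm,
\begin{align}
W_m^*\hat aW_m&=\Op(I_ma)+O(\kappa^{-1}\norm{a}_{C^k}),\label{eq:toep}\\
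S_\kappa(m)^*\Op(b)S_\kappa(m)&=\Op(b\circ\alpha_m)+O(\kappa^{-1}\norm{b}_{C^k}).\label{eq:egorov}
\end{align}
\end{lemma}

\begin{proof}
We write $\equiv$ for equality up to errors of the stated size. Suppose first that $a$ has compact support and that the medium is homogeneous. Up to such an error, $W_0^*\hat aW_0$ has the kernel
\[
\Big(\frac{\kappa}{2\pi}\Big)^{n-1}\int e^{i\kappa x\cdot(\omega-\theta)}a(x,\omega)\,dx .
\]
Only a neighbourhood of $\omega=\theta$ contributes. There we write $x=y+t(\omega+\theta)/|\omega+\theta|$ with $y\perp\omega+\theta$. The phase does not depend on $t$, and we obtain a pseudodifferential operator with principal symbol $I_0a$.

For general $m$, choose $\vartheta\in C_c^\infty((-3,-2))$ with integral $1$. Define $a_-(\gamma_z(t))=I_ma(z)\vartheta(t)$, and extend $a_-$ off $\Sigma$ by homogeneity in $\xi$ and a cutoff near $|\xi|=1$. Then $I_0a_-=I_ma_-=I_ma$, and $x\cdot\xi\le-2|\xi|$ on $\supp a_-$. The function $a-a_-$ has integral zero along every ray, so its primitive along the rays has compact support in $\Sigma$. Extending this primitive, we obtain
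\[
a-a_-=H_pc+ep,
\]
where $c$ has compact support and $e$ is a symbol of order $-2$ with compact support in $x$. With $P=\frac12(-\kappa^{-2}\Delta-m)$ this gives $\hat a-\hat a_-\equiv i\kappa[P,\hat c]+\hat eP$. All these operators have compactly supported kernels, and $PW_m=0$. Hence \eqref{eq:res} yields $W_m^*\hat aW_m\equiv W_m^*\hat a_-W_m$.

For $|x'|\le1$ and $|x|\ge3/2$ the kernel $G_0(x,x')$ oscillates with the covector $(x-x')/|x-x'|$, whose inner product with $x$ is positive. By nonstationary phase, $\hat a_-G_0$ and $\hat a_-^*G_0$ are $O(\kappa^{-3}\norm{a}_{C^k})$ on $L^2(B_1)$. Since $W_m-W_0=\kappa^2G_0(m-1)W_m$, we conclude that
\[
W_m^*\hat a_-W_m\equiv W_0^*\hat a_-W_0\equiv\Op(I_ma).
\]

For \eqref{eq:egorov}, let $a_+(y+t\omega,\omega)=b(\omega,y)\vartheta(-t)$, extended in the same way. Then $I_0a_+=b$ and $I_ma_+=b\circ\alpha_m$. Writing $S=S_\kappa(m)$, the formula for $G_0-G_0^*$ gives $W_m=W_0S+\kappa^2G_0^*(m-1)W_m$. The last term is incoming while $a_+$ is outgoing, so as above
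\[
\Op(b\circ\alpha_m)\equiv W_m^*\hat a_+W_m\equiv S^*W_0^*\hat a_+W_0S\equiv S^*\Op(b)S. \qedhere
\]
\end{proof}

We now show that data with an error of order one already determine the scattering relation very accurately. The same proof gives any exponent below $1$ if $s$ is large enough.

\begin{lemma}\label{lem:lens}
If $m_1,m_2\in\cM$ and $\norm{S_1-S_2}\le1/2$, then $\norm{\alpha_1-\alpha_2}_{L^\infty}\lesssim\kappa^{-10/11}$.
\end{lemma}

\begin{proof}
Let $b$ be one of the coordinate functions on $Z$, multiplied by a cutoff that equals $1$ for $|y|\le1$. Put
\[
f=b\circ\alpha_1-b\circ\alpha_2,\qquad\theta=\norm{f}_{L^\infty},\qquad B_j=\Op(b\circ\alpha_j),\qquad D=B_1-B_2 .
\]
We have to bound $\theta$, and we may assume $\theta\ge\kappa^{-1}$. Since $f$ is bounded in $C^{10k}$, interpolation gives $\norm{f}_{C^k}\lesssim\theta^{9/10}$. By \eqref{eq:Op},
\[
\norm{D}\ge\theta-C\kappa^{-1/2}\theta^{9/10}\ge\theta/2,\qquad\norm{[B_2,D]}\lesssim\kappa^{-1}\theta^{9/10}.
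\]
For all $t>0$ we have $\norm{S_1^*e^{it\Op(b)}S_1-S_2^*e^{it\Op(b)}S_2}\le2\norm{S_1-S_2}\le1$. Hence \eqref{eq:egorov} and Duhamel's formula give $\norm{e^{itB_1}-e^{itB_2}}\le1+Ct/\kappa$. Also $\norm{e^{itB_1}-e^{itB_2}e^{itD}}\le\frac{t^2}{2}\norm{[B_2,D]}$. It follows that
\[
\norm{e^{itD}-\Id}\le1+Ct\kappa^{-1}+Ct^2\kappa^{-1}\theta^{9/10}.
\]
Take $t=\pi/\norm{D}\le2\pi/\theta$. Then the left hand side equals $2$, so $1\lesssim\kappa^{-1}\theta^{-11/10}$.
\end{proof}

\section{From rays to stability estimates}\label{sec:rays}

In this section either all elements of $\cM$ satisfy (S), or all are smooth and satisfy (H). Estimates of the following type are known \cite{SU04,FSU08,UV16,SUV16}. We derive the uniform version that we need at the end of the section.

\begin{lemma}\label{lem:ray}
For $m,m_1,m_2\in\cM$ and $h\in H^{-1/2}_{\ol B_1}$ one has
\begin{align}
\norm{h}_{H^{-1/2}}&\sim\norm{I_mh}_{L^2(Z)},\label{eq:xray}\\
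\norm{m_1-m_2}_{H^{-1/2}}&\lesssim\norm{\alpha_1-\alpha_2}_{L^\infty}.\label{eq:lensstab}
\end{align}
\end{lemma}

We first use it to exclude cycle skipping.

\begin{lemma}\label{lem:skip}
Let $m_1,m_2\in\cM$ satisfy $\norm{S_1-S_2}\le1/2$. Put $h=m_1-m_2$ and $A=\frac\kappa2W_1^*hW_1$. Then $\norm{h}_{C^k}\lesssim\kappa^{-3/4}$, and for all $f\in L^2(\mS^{n-1})$,
\begin{equation}\label{eq:skip}
\norm{Af}_{L^2}\le2\norm{(S_1-S_2)f}_{L^2}+C\kappa^{1/4}\norm{h}_{C^k}\norm{f}_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
The bound for $h$ follows from Lemma~\ref{lem:lens}, \eqref{eq:lensstab} and \eqref{eq:interp}. In particular, Section~\ref{sec:S} applies to $m(\tau)=m_2+\tau h$ for $0\le\tau\le1$. By \eqref{eq:ident}, the unitary operators $U(\tau)=S_2^*S_\kappa(m(\tau))$ satisfy
\[
U'(\tau)=iU(\tau)A(\tau),\qquad A(\tau)=\tfrac\kappa2W_{m(\tau)}^*hW_{m(\tau)} .
\]
The rays depend in a Lipschitz way on the index, so $\norm{I_{m(\tau)}h-I_1h}_{C^k}\lesssim\norm{h}_{C^{k+2}}^2$. After increasing $k$, \eqref{eq:toep} and Duhamel's formula give
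\begin{equation}\label{eq:duh}
\norm{S_2^*S_1-e^{iA}}\le\sup_\tau\norm{A(\tau)-A}\lesssim\norm{h}_{C^k}+\kappa\norm{h}_{C^k}^2\lesssim\kappa^{1/4}\norm{h}_{C^k}.
\end{equation}
Thus $\norm{e^{iA}-\Id}\le\frac12+O(\kappa^{-1/2})$.

By \eqref{eq:toep} and \eqref{eq:Op}, every value of the function $g=\frac\kappa2I_1h$ lies within $C\kappa^{1/2}\norm{h}_{C^k}=O(\kappa^{-1/4})$ of the spectrum of $A$. Since $|e^{\pm i}-1|>0.9$, the function $g$ omits the values $\pm1$. It is continuous and compactly supported on the connected space $Z$, so $|g|<1$. Now \eqref{eq:toep} and \eqref{eq:Op} give $\norm{A}\le\pi$. Since $|t|\le2|e^{it}-1|$ on $[-\pi,\pi]$, the spectral theorem gives $\norm{Af}\le2\norm{(e^{iA}-\Id)f}$. Together with \eqref{eq:duh} this proves \eqref{eq:skip}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Put $\delta=\norm{S_1-S_2}$. The claims are trivial if $\kappa$ is bounded or if $\delta>1/2$. Otherwise \eqref{eq:toep}, \eqref{eq:Op} and \eqref{eq:skip} give
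\[
\tfrac\kappa2\norm{I_1h}_{L^\infty}\le\norm{A}+C\kappa^{1/2}\norm{h}_{C^k}\le2\delta+C\kappa^{1/2}\norm{h}_{C^k}.
\]
By \eqref{eq:xray}, $\norm{h}_{H^{-1/2}}\lesssim\kappa^{-1}\delta+\kappa^{-1/2}\norm{h}_{C^k}$. We may assume $N\ge\max\{k,3\}$. Using \eqref{eq:interp} with $\mu$ close to $1$ and Young's inequality, we get
\[
\norm{h}_{C^N}\lesssim\kappa^{\frac1N}\norm{h}_{H^{-1/2}}+\kappa^{-N}\lesssim\kappa^{\frac1N-1}\delta+\kappa^{-\frac16}\norm{h}_{C^N}+\kappa^{-N}.
\]
The middle term can be absorbed.
\end{proof}

It remains to prove Lemma~\ref{lem:ray}. We use two uniqueness theorems.
\begin{itemize}
\item[(U1)] If $m\in\cM$, $h\in C^3$ is supported in $\ol B_1$ and $I_mh=0$, then $h=0$.
\item[(U2)] If $m_1,m_2\in\cM$ and $\alpha_1=\alpha_2$, then $m_1=m_2$.
\end{itemize}
Under (S) these are Mukhometov's theorems \cite{Muk77,Muk81}, which hold for finitely smooth metrics; see also \cite{SU04,PSU23}. Under (H) the spheres $|x|=r$ form a strictly convex foliation, and they are the theorems of Uhlmann and Vasy \cite{UV16} and of Stefanov, Uhlmann and Vasy \cite{SUV16}. For (U2), recall that the scattering relation determines the differential of the travel time, and hence the travel time itself; see e.g.\ \cite[Section~2]{CKSU26}.

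\begin{proof}[Proof of Lemma~\ref{lem:ray}]
For a compactly supported weight $w$ on $\Sigma$ write $I^wh=I_m(wh)$. Suppose that no ray joins two conjugate points of $\supp w$. Then $(I^w)^*I^w$ is a pseudodifferential operator of order $-1$. Its principal symbol at $(x,\eta)$ is a positive multiple of $|\eta|^{-1}$ times the integral of $|w(x,\xi)|^2$ over $\xi\perp\eta$ \cite{SU04,FSU08}. In particular $I^w:H^{-1/2}\to L^2$ is bounded. A partition of unity in the variable $t$ of $\gamma_z(t)$ extends this bound to all weights, and gives $\norm{I_mh}_{L^2}\lesssim\norm{h}_{H^{-1/2}}$.

If the symbol is elliptic over the support of a cutoff $\phi$, a parametrix gives
\begin{equation}\label{eq:ell}
\norm{\phi h}_{H^{-1/2}}\lesssim\norm{I^wh}_{L^2}+\norm{h}_{H^{-3/2}}.
\end{equation}
We claim that
\begin{equation}\label{eq:fred}
\norm{h}_{H^{-1/2}}\lesssim\norm{I_mh}_{L^2}+\norm{h}_{H^{-3/2}}.
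\end{equation}
Under (S) this is \eqref{eq:ell}, with $w=1$ over a small neighbourhood of $\ol B_1$.

Under (H) we strip layers, as in \cite{UV16}. Along a ray, $\frac{d^2}{dt^2}|x(t)|^2=2m+x\cdot\nabla m\ge c>0$. Thus $|x(t)|^2$ attains its minimum $\ell(z)$ at a unique time $t_0(z)$, and both depend smoothly on $z$. Choose $\tau>0$ so that there are no conjugate points within time $4\tau$. Choose $\sigma>0$ so that $|x(t)|^2\ge\ell+6\sigma$ for $|t-t_0|\ge\tau$. Let $\beta\in C_c^\infty((-2,2))$ equal $1$ on $[-1,1]$, and for $r\ge0$ set
\[
\beta_r(z)=\beta\big((\ell(z)-r)/\sigma\big),\qquad w(\gamma_z(t))=\beta_r(z)\,\beta\big((t-t_0(z))/\tau\big).
\]
Since $n\ge3$, for every $(x,\eta)$ there is a ray through $x$ orthogonal to both $x$ and $\eta$. Hence $(I^w)^*I^w$ is elliptic where $||x|^2-r|\le\sigma$. Moreover, $\beta_rI_mh-I^wh$ involves $h$ only where $|x|^2\ge r+4\sigma$. Let $\chi_r$ be smooth, equal to $0$ for $|x|^2\le r-\sigma$ and to $1$ for $|x|^2\ge r$. Then \eqref{eq:ell} with $\phi=\chi_r-\chi_{r+\sigma}$ gives
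\[
\norm{\chi_rh}_{H^{-1/2}}\lesssim\norm{I_mh}_{L^2}+\norm{\chi_{r+\sigma}h}_{H^{-1/2}}+\norm{h}_{H^{-3/2}}.
\]
We have $\chi_0=1$, and $\chi_rh=0$ for $r>1+\sigma$. Finitely many iterations prove \eqref{eq:fred}.

Suppose that the remaining inequality in \eqref{eq:xray} fails. Then there are $m^{(l)}\to m$ in $\cM$ and $h_l$ with $\norm{h_l}_{H^{-1/2}}=1$ and $I_{m^{(l)}}h_l\to0$. A subsequence of $h_l$ converges weakly in $H^{-1/2}$ and strongly in $H^{-3/2}$ to some $h$. We have $I_mh=0$, and $h\ne0$ by \eqref{eq:fred}. Elliptic regularity, applied layer by layer under (H), gives $h\in C^3$. This contradicts (U1).

To prove \eqref{eq:lensstab}, let $h=m_1-m_2$. By (U2) and compactness we may assume that $h$ is small. Let $b$ be a coordinate function on $Z$. Let $\tilde b$ be a function defined near $\{p_2=0\}$, constant along the flow of $H_{p_2}$, and equal to $b(z)$ on the ray of $m_2$ labelled by $z$. Along a ray of $m_1$ the derivative of $\tilde b$ is $\frac12H_{\tilde b}h$, and this ray stays within $O(\norm{h}_{C^1})$ of the corresponding ray of $m_2$. Integration gives
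\[
b\circ\alpha_2^{-1}\circ\alpha_1-b=\tfrac12I_2(H_{\tilde b}h)+O(\norm{h}_{C^2}^2).
\]
The field $H_{\tilde b}$ is tangent to $\{p_2=0\}$, commutes with $H_{p_2}$, and induces $H_b$ on $Z$ up to sign. Hence $I_2(H_{\tilde b}h)=\pm H_bI_2h$. The fields $H_b$ span $TZ$, and $I_2h$ vanishes for $|y|\ge1$. By \eqref{eq:xray},
\[
\norm{h}_{H^{-1/2}}\lesssim\norm{dI_2h}_{L^\infty}\lesssim\norm{\alpha_1-\alpha_2}_{L^\infty}+\norm{h}_{C^2}^2 .
\]
By \eqref{eq:interp} the last term is $O(\norm{h}_{H^{-1/2}}^{3/2})$, so it can be absorbed.
\end{proof}

\section{The stable region}\label{sec:stable}

In this section all elements of $\cM$ are simple, and $0<\eps<1$ is fixed. The key estimate concerns two media that differ by much less than a wavelength.

\begin{lemma}\label{lem:key}
Let $\kappa$ be large, and let $m_1,m_2\in\cM$ satisfy $\norm{m_1-m_2}_{C^k}\le\kappa^{-5/4}$. If $h\in H^1_{\ol B_1}$ and $\nu_{m_1}(h)\le(2-\eps)\kappa$, then
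\[
\norm{h}_{H^{-1/2}}\lesssim\kappa^{-\frac{n-1}{2}}\norm{W_2^*hW_1}_{\HS}.
\]
\end{lemma}

We postpone its proof and first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $h=m_1-m_2$ satisfy \eqref{eq:hyp}, and put
\[
\cE=\kappa^{-\frac{n+1}{2}}\norm{(S_1-S_2)\Pi}_{\HS}.
\]
Since $\Pi$ has rank $\lesssim\kappa^{n-1}$, it suffices for \eqref{eq:lip} to show $\norm{h}_{H^{-1/2}}\lesssim\cE$. Interpolation between $H^{-1/2}$ and $H^1$ and the bound on $\nu_{m_1}(h)$ give
\begin{equation}\label{eq:bern}
\norm{h}_{L^2}\lesssim\kappa^{1/2}\norm{h}_{H^{-1/2}}.
\end{equation}
By \eqref{eq:tail}, we may therefore replace $W_2^*hW_1$ by $W_2^*hW_1\Pi$ in Lemma~\ref{lem:key}.

We apply that lemma first to the pair $(m_1,m_1)$. Using \eqref{eq:skip} on an orthonormal basis of the range of $\Pi$, we obtain
\[
\norm{h}_{H^{-1/2}}\lesssim\kappa^{-\frac{n+1}{2}}\norm{A\Pi}_{\HS}\lesssim\cE+\kappa^{-3/4}\norm{h}_{C^k}\lesssim\cE+\kappa^{-3/2}.
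\]
If $\cE\ge\kappa^{-3/2}$, we are done. Otherwise $\norm{h}_{H^{-1/2}}\lesssim\kappa^{-3/2}$, and \eqref{eq:interp} gives $\norm{h}_{C^k}\le\kappa^{-5/4}$. Now Lemma~\ref{lem:key} applies to the pair $(m_1,m_2)$, and \eqref{eq:ident} yields
\[
\norm{h}_{H^{-1/2}}\lesssim\kappa^{-\frac{n-1}{2}}\norm{W_2^*hW_1\Pi}_{\HS}=2\cE .
\]

For \eqref{eq:incr} we may assume that $\kappa\ge\kappa_0$ and $\norm{S_1-S_2}\le1/2$. If $\nu_{m_1}(h)\le\kappa$, we use \eqref{eq:lip} and \eqref{eq:bern}. If $\nu_{m_1}(h)>\kappa$, then $\kappa\norm{h}_{L^2}\lesssim\norm{h}_{H^1}\lesssim\norm{h}_{L^2}^{1-1/s}$, so $\norm{h}_{L^2}\lesssim\kappa^{-s}$.
\end{proof}

\subsection{The spectral kernel}

By compactness there are $1<R<R'$ such that $\ol B_{R'}$ is a simple manifold for every metric $g=m\,dx^2$ with $m\in\cM$; see \cite{PSU23}. For $x,y\in\ol B_{R'}$ let $d(x,y)$ be the distance, and let $\Theta(x,y)$ be the Riemannian Jacobian of $\exp_x$ at $\exp_x^{-1}y$. Set
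\[
v(x,y)=-\sqrt{m(x)}\,\exp_x^{-1}y,\qquad a_0(x,y)=(m(x)m(y))^{\frac{n-2}{4}}\,\Theta(x,y)^{-1/2}.
\]
Then $|v|=d$, and $v=V(x,y)(x-y)$ for a matrix $V$ with $V(x,x)=\sqrt{m(x)}\,\Id$. The usual formula for the normal operator of the X-ray transform \cite{SU04,PSU23} says that
\begin{equation}\label{eq:normal}
I_m^*I_m\ \text{ has the kernel }\ 2a_0^2\,d^{1-n}\ \text{ with respect to $dy$.}
\end{equation}

We call a kernel \emph{negligible} if it is $O(\kappa^{-L})$ in $C^L$. Bounds for amplitudes are also meant in $C^L$. Here $L$ can be prescribed freely if $k$ and $s$ are large, and a value depending only on $n$ will suffice.

\begin{lemma}\label{lem:had}
On $\ol B_R\times\ol B_R$ the kernel $E_m$ of $(2\pi/\kappa)^{n-1}W_mW_m^*$ is real and symmetric. Up to a negligible kernel,
\[
E_m(x,y)=\int_{\mS^{n-1}}e^{i\kappa v(x,y)\cdot\omega}\,b(x,y,\omega;\kappa)\,d\omega,\qquad b=a_0+O(\kappa^{-1}).
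\]
\end{lemma}

\begin{proof}
Write $G_0(x,y)=\Phi_0(|x-y|)$ and $\Phi_j=(\partial/\partial(\kappa^2))^j\Phi_0$. With $\mu=\frac{n-2}2$, the function $\Phi_j(r)$ is a constant multiple of $(\kappa/r)^{\mu-j}H^{(1)}_{\mu-j}(\kappa r)$. Hence $\Phi_J(d)$ is negligible if $J$ is large.

The operator $m^{-\frac{n+2}4}\Delta\,m^{\frac{n-2}4}$ differs from $\Delta_g$ by a real potential. Hadamard's construction \cite[Section~17.4]{Hor85} therefore gives real functions $a_1,\dots,a_J$, independent of $\kappa$, such that
\[
H=\sum_{j=0}^Ja_j\Phi_j(d)\quad\text{satisfies}\quad(-\Delta_x-\kappa^2m)H=\delta_y-(\Delta_xa_J)\Phi_J(d).
\]
Let $\chi\in C_c^\infty(B_{R'})$ equal $1$ near $\ol B_R$. For $y\in\ol B_R$ we obtain
\[
G_m(\cdot,y)=\chi H(\cdot,y)+G_mf_y,\qquad f_y=[\Delta,\chi]H(\cdot,y)+\chi(\Delta_xa_J)\Phi_J(d).
\]

We claim that $G_0f_y(x)$ is negligible on $\ol B_R\times\ol B_R$. This is clear for the second term of $f_y$. The first term gives an oscillatory integral over $x'\in\supp\nabla\chi$ with phase $|x-x'|+d(x',y)$. Rays are straight outside $B_R$, so the $x'$-gradient of each summand has the form $(x'-x'')/|x'-x''|$ with $x''\in\ol B_R$. Both have radial components bounded from below, and integration by parts proves the claim. Since $G_mf_y=G_0f_y+\kappa^2G_m(m-1)G_0f_y$, the bound \eqref{eq:res} and elliptic regularity show that $G_m-H$ is negligible.

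The kernel $G_m$ is symmetric, so by \eqref{eq:ident} the kernel of $W_mW_m^*$ is $4\kappa\operatorname{Im}G_m$. Finally,
\[
\operatorname{Im}\Phi_j(|v|)=\tfrac14(2\pi)^{1-n}\Big(\frac1{2\kappa}\frac{\partial}{\partial\kappa}\Big)^j\Big(\kappa^{n-2}\int_{\mS^{n-1}}e^{i\kappa v\cdot\omega}\,d\omega\Big),
\]
and each derivative gains a factor $\kappa^{-1}$ in the amplitude.
\end{proof}

\subsection{The normal operator}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Write $m=m_1$, and let $v,d,a_0$ belong to $m$. By the implicit function theorem, the functions $v$ and $a_0$ of the two media differ by $O(\kappa^{-5/4})$. We move the factor $e^{i\kappa(v_2-v_1)\cdot\omega}$ into the amplitude. Then, up to negligible kernels,
\begin{equation}\label{eq:Ej}
E_j=\int_{\mS^{n-1}}e^{i\kappa v\cdot\omega}b_j\,d\omega,\qquad b_j=a_0+O(\kappa^{-1/4}),\qquad j=1,2.
\end{equation}
Let $\chi\in C_c^\infty(B_R)$ be real and equal to $1$ near $\ol B_1$, and put $Fu=\kappa^{-\frac{n-1}2}W_2^*(\chi u)W_1$. The operator $K=F^*F$ has the kernel
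\[
K(x,y)=c_n\kappa^{n-1}\chi(x)\chi(y)E_1(x,y)E_2(x,y).
\]
Here and below $c_n$ denotes a positive dimensional constant. Put $\eta=\eps/5$. Choose real cutoffs $\psi,\tilde\psi$ on $[0,\infty)$ with
\begin{align*}
&\psi=1\text{ on }[0,2-4\eta],&&\supp\psi\subset[0,2-3\eta],\\
&\tilde\psi=1\text{ on }[0,2-2\eta],&&\supp\tilde\psi\subset[0,2-\eta].
\end{align*}

\medskip\noindent\textbf{Step 1: decomposition of the kernel.}
We claim that $K=K_1+K_2+K_3$, where, uniformly in $\kappa$:
\begin{itemize}
\item $K_1$ is a pseudodifferential operator with symbol bounded in $S^{-1}_{1,0}$. Its principal symbol satisfies $|k_1(x,\xi)|\gtrsim|\xi|^{-1}$ when $\chi(x)=1$ and $1\le|\xi|\le(2-2\eta)\kappa\sqrt{m(x)}$.
\item $K_2$ has a kernel bounded in $C^L$.
\item $K_3$ is a superposition, of total mass $O(\kappa^{n-1})$, of kernels $e^{i\kappa\varphi(x,y)}c(x,y)$ with $\varphi$ and $c$ bounded in $C^L$. On $\supp c$ one has $|\nabla_x\varphi|\ge(2-\frac52\eta)\sqrt{m(x)}$ and $|\nabla_y\varphi|\gtrsim1$.
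\end{itemize}

We split $K$ by a smooth cutoff to $|x-y|\le r_0$, where $r_0$ is small and fixed. Away from the diagonal, stationary phase in \eqref{eq:Ej} gives
\begin{equation}\label{eq:far}
K=c_n\chi(x)\chi(y)\big(a_0^2d^{1-n}+O(\kappa^{-1/4})\big)+e^{2i\kappa d}c_++e^{-2i\kappa d}c_-
\end{equation}
with bounded amplitudes $c_\pm$. The first term and all negligible kernels go into $K_2$. The other two terms go into $K_3$, since $|\nabla_xd|=\sqrt{m(x)}$ and $|\nabla_yd|=\sqrt{m(y)}$.

Near the diagonal we use the coarea formula \cite[Lemma~3.5]{KSZ24}. It states that the map $(\omega,\theta)\mapsto\omega+\theta$ pushes $d\omega\,d\theta$ forward to the measure $c_n|\zeta|^{-1}(4-|\zeta|^2)^{\frac{n-3}2}d\zeta$ on $B_2$. By rotation invariance the measure on each fibre is uniform. Therefore, up to a negligible kernel,
\begin{equation}\label{eq:near}
\kappa^{n-1}E_1E_2=c_n\int_{B_{2\kappa}}e^{iv\cdot\xi}\,|\xi|^{-1}\big(4-|\xi/\kappa|^2\big)^{\frac{n-3}{2}}\beta(x,y,\xi/\kappa)\,d\xi .
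\end{equation}
Here $\beta(x,y,\zeta)$ is the mean of $b_1(x,y,\frac\zeta2+\tau)\,b_2(x,y,\frac\zeta2-\tau)$ over all $\tau\perp\zeta$ with $|\tau|^2=1-|\zeta|^2/4$.

For $|\zeta|\le2-\eta$ we have $\beta=a_0^2+O(\kappa^{-1/4})$, with derivatives, as a function of $(x,y,|\zeta|,\zeta/|\zeta|)$. Thus, after multiplication by $\tilde\psi(|\xi|/\kappa)$, the amplitude in \eqref{eq:near} is bounded in $S^{-1}_{1,0}$ away from $\xi=0$. A small fixed neighbourhood of $\xi=0$ contributes to $K_2$, because $|\xi|^{-1}$ is integrable there. Writing $v\cdot\xi=(x-y)\cdot V^{\mathsf T}\xi$ and changing variables, we obtain $K_1$.

The rest of \eqref{eq:near} involves the phases $\varphi=v\cdot\zeta$ with $2-2\eta\le|\zeta|\le2$. If $r_0$ is small, it has the form required for $K_3$. Note that the weight $(4-|\zeta|^2)^{\frac{n-3}2}$ is integrable also when $n=2$.

\medskip\noindent\textbf{Step 2: an estimate up to a compact term.}
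Let $\chi_1$ be a real cutoff that equals $1$ near $\ol B_1$ and is supported where $\chi=1$. Let $\rho(\xi)$ be smooth, equal to $0$ for $|\xi|\le1$ and to $1$ for $|\xi|\ge2$. Define
\[
\psi_\kappa(x,\xi)=\psi\Big(\frac{|\xi|}{\kappa\sqrt{m(x)}}\Big),\qquad\Psi=\psi_\kappa(x,D)^*\chi_1,\qquad\ol q=\frac{\chi_1\rho\,\psi_\kappa}{\br{\xi}\,k_1},\qquad Q=q(x,D).
\]
The symbols $\psi_\kappa$ and $q$ are bounded in $S^0_{1,0}$, uniformly in $\kappa$.

The Fourier transform of $Q^*u$ is $\int e^{-ix\cdot\xi}\,\ol q(x,\xi)u(x)\,dx$. On $\supp q$, the phases $\kappa\varphi(x,y)-x\cdot\xi$ that come from $K_3$ have $x$-gradient $\gtrsim\kappa$. Hence $Q^*K_3$ is bounded from $H^{-3/2}$ to $H^{1/2}$. The same is true of $Q^*K_2$, and the symbol calculus for $Q^*K_1$ gives
\begin{equation}\label{eq:param}
Q^*F^*F=\br{D}^{-1}\Psi+O(1)_{H^{-3/2}\to H^{1/2}}.
\end{equation}
In particular $\norm{FQu}_{\HS}^2=(Q^*F^*FQu,u)\lesssim\norm{u}_{H^{-1/2}}^2$. By duality, $Q^*F^*$ is bounded from $\HS$ to $H^{1/2}$. Now \eqref{eq:param} yields
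\begin{equation}\label{eq:Psi}
\norm{\Psi h}_{H^{-1/2}}\lesssim\norm{Fh}_{\HS}+\norm{h}_{H^{-3/2}}.
\end{equation}

Next we use the assumption on $h$. We have
\[
|\zeta|^2-(2-5\eta)^2m+4\norm{m}_{L^\infty}\psi(|\zeta|/\sqrt m)^2\gtrsim\br{\zeta}^2 .
\]
Since $\chi_1h=h$, the semiclassical G\aa rding inequality gives
\[
c\norm{h}_{L^2}^2\le\kappa^{-2}\norm{\nabla h}_{L^2}^2-(2-\eps)^2\!\int m|h|^2\,dx+4\norm{m}_{L^\infty}\norm{\Psi h}_{L^2}^2\lesssim\norm{\Psi h}_{L^2}^2 .
\]
The Fourier transform of $\Psi h$ agrees with that of $h$ for $|\xi|\le c\kappa$ and vanishes for $|\xi|\ge C\kappa$. Hence
\[
\norm{h}_{H^{-1/2}}\lesssim\norm{\Psi h}_{H^{-1/2}}+\kappa^{-1/2}\norm{h}_{L^2}\lesssim\norm{\Psi h}_{H^{-1/2}}.
\]
Together with \eqref{eq:Psi} this proves
\begin{equation}\label{eq:fred2}
\norm{h}_{H^{-1/2}}\lesssim\norm{Fh}_{\HS}+\norm{h}_{H^{-3/2}}.
\end{equation}

\medskip\noindent\textbf{Step 3: removal of the compact term.}
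Suppose that the lemma is false. Then there are $\kappa_l\to\infty$, pairs of media and functions $h_l$ as in the statement, with $\norm{h_l}_{H^{-1/2}}=1$ and $\norm{F_lh_l}_{\HS}\to0$. Along a subsequence both media converge to some $m\in\cM$, and $h_l\to h$ weakly in $H^{-1/2}$ and strongly in $H^{-3/2}$. By \eqref{eq:fred2}, $h\ne0$.

Fix $\phi\in C_c^\infty(\mR^n)$. By Step~1 the functions $F_l^*F_l\phi$ are bounded in $H^{3/2}$; for the part $K_3$ one integrates by parts in $y$. In particular $\norm{F_l\phi}_{\HS}$ is bounded. Stationary phase in \eqref{eq:Ej} gives $|E_j|\lesssim(1+\kappa d)^{-\frac{n-1}2}$, so the kernels of $F_l^*F_l$ are $O(|x-y|^{1-n})$. It now follows from \eqref{eq:far} and \eqref{eq:normal} that $F_l^*F_l\phi\to c_n\chi I_m^*I_m(\chi\phi)$ in distributions, and hence weakly in $H^{3/2}$. Therefore
\[
c_n(I_mh,I_m(\chi\phi))_{L^2(Z)}=\lim_{l\to\infty}(F_lh_l,F_l\phi)_{\HS}=0 .
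\]
Letting $\phi\to h$ in $H^{-1/2}$ gives $I_mh=0$. This contradicts \eqref{eq:xray}.
\end{proof}

\section{The unstable region}\label{sec:unstable}

Let $m$ be smooth and nontrapping, and let $h$ be real, supported in $\ol B_1$ and small in $C^3$. By \eqref{eq:ident} and \eqref{eq:res},
\begin{equation}\label{eq:taylor}
\norm{S_\kappa(m+h)-S_\kappa(m)}\lesssim\kappa\norm{W_m^*hW_m}+\kappa^2\norm{h}_{L^\infty}^2 .
\end{equation}
This transfers instability from $F_\kappa$ to the nonlinear problem. Let $u(x,\omega)$ be the total wave generated by $e^{i\kappa x\cdot\omega}$. The kernel of $F_\kappa h$ is $c_n\kappa^{\frac{n-1}2}\int h\,u(\cdot,\omega)\ol{u(\cdot,\theta)}\,dx$. In this section wave front sets are semiclassical.

\subsection{Beyond the diffraction limit}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $X$ be the span of the Dirichlet eigenfunctions of $-m^{-1}\Delta$ in $B_1$ with eigenvalue at most $(2-\eps')^2\kappa^2$. By Weyl's law, $\dim X\ge(1-\eps)\cD_\kappa$ if $\eps'$ is small and $\kappa$ is large. Lemma~\ref{lem:key} with $m_1=m_2=m$ applies to every $h\in X$, and the max-min principle gives \eqref{eq:sv1}.

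By \eqref{eq:res} and ellipticity, the functions $u(\cdot,\omega)$ are polynomially bounded and microlocalized to $|\xi|^2=m(x)$, uniformly in $\omega$. Their products are therefore microlocalized to $|\xi|^2\le4m(x)$. Let
\[
\Gamma=\{(x,\xi):|x|\le1,\ |\xi|^2\le4m(x)\},\qquad\text{so that}\quad\cD_\kappa=(\kappa/2\pi)^n|\Gamma| .
\]
If $a\in C_c^\infty(T^*\mR^n)$ equals $1$ near $\Gamma$, it follows that $F_\kappa(\Id-\hat a)=O(\kappa^{-\infty})$ on $H^{-1/2}_{\ol B_1}$. Choose $a$, and a real $a'\in C_c^\infty$ equal to $1$ near $\supp a$, such that $|\supp a'|<(1+\eps/2)|\Gamma|$. Let $\Pi'$ be the spectral projection of the Weyl quantization of $a'$ for the interval $[1/2,\infty)$. Then $(\Id-\Pi')\hat a=O(\kappa^{-\infty})$, and by the semiclassical Weyl law $\Pi'$ has rank less than $(1+\eps)\cD_\kappa$ \cite{Zwo12}. Thus $F_\kappa$ is within $O(\kappa^{-\infty})$ of an operator of at most this rank, which proves \eqref{eq:sv2}.

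Choose $\xi_0$ and a real nonzero $\phi\in C_c^\infty(B_1)$ with $2\sqrt m<|\xi_0|<(2+\eps)\sqrt m$ on $\supp\phi$. Let $h=c\kappa^{-s}\phi(x)\cos(\kappa\xi_0\cdot x)$ with $c$ small. Then $m+h\in\cM$, $\nu_m(h)\le(2+\eps)\kappa$, $\norm{h}_{L^2}\sim\kappa^{-s}$ and $\norm{h}_{H^{-1/2}}\sim\kappa^{-s-1/2}$. The wave front set of $h$ misses $\Gamma$, so \eqref{eq:taylor} gives $\norm{S_\kappa(m+h)-S_\kappa(m)}\lesssim\kappa^{2-2s}$. This shows that the number $2$ and the term $\kappa^{-s}$ are optimal.

Finally let $h=t\phi$ with $t\to0$. By \eqref{eq:ident}--\eqref{eq:tail} the two scattering matrices differ by $O(\kappa t)$ in operator norm and by $O(\kappa^{\frac{n+1}2}t)$ in Hilbert--Schmidt norm. Hence the powers in \eqref{eq:lip} are optimal.
\end{proof}

\subsection{Conjugate points in the plane}

\begin{proof}[Proof of Theorem~\ref{thm:4}{\rm(a)}]
We use the classical high frequency asymptotics in a nontrapping medium \cite{Vai77}. Modulo $O(\kappa^{-\infty})$, locally in $x$, the function $u(x,\omega)$ is a Lagrangian distribution with nonvanishing principal symbol. Its Lagrangian consists of the points $(x,\xi;\omega,y)$ with $(x,\xi)$ on the ray $\gamma_{(\omega,y)}$. In this proof we identify $(\omega,y)\in Z$ with the covector $y$ at $\omega$. Consider
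\[
Th(\omega,\theta)=\int h(x)u(x,\omega)u(x,\theta)\,dx .
\]
This function is symmetric in $(\omega,\theta)$. Since $W_mW_m^*$ has a real kernel, $\norm{F_\kappa h}_{\HS}=c\kappa^{1/2}\norm{Th}_{L^2}$.

The Lagrangian projects submersively to $x$, so the product of the two distributions is again Lagrangian. Thus $T$ is a Fourier integral operator. It relates $(x,-\xi-\xi')$ to $(z,z')$ whenever $(x,\xi)$ lies on $\gamma_z$ and $(x,\xi')$ lies on $\gamma_{z'}$. Suppose that $\xi$ and $\xi'$ are linearly independent. In the plane, their sum then determines them up to order, and it determines them smoothly. So near such a point $T$ is elliptic and associated with a canonical graph. The only other branch over $(x,-\xi-\xi')$ is the one with $z$ and $z'$ exchanged.

The exponential map is not injective in any neighbourhood of a conjugate point \cite{War65}. Hence there are two distinct, arbitrarily close rays that meet at two points $x_1,x_2\in B_1$. Let $z$ label the first ray, and let $z'$ label the second one with its orientation reversed. Their covectors $\xi_i,\xi_i'$ at $x_i$ are linearly independent. Given $\eps>0$, we can arrange $|\xi_i+\xi_i'|<\eps$. The points $\rho_i=(x_i,-\xi_i-\xi_i')$ are distinct, because $z\ne z'$ and $(z,t)\mapsto\gamma_z(t)$ is injective.

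Let $e$ be a coherent state at $(z,z')$. By ellipticity there are $h_i\in C_c^\infty(B_1)$, microlocalized at $\rho_i$, such that $Th_i=e$ microlocally near $(z,z')$. Their norms are bounded above and below by powers of $\kappa$. The function $T(h_1-h_2)$ is microlocalized to the two points $(z,z')$ and $(z',z)$. It vanishes microlocally at the first by construction, and at the second by symmetry. So it is $O(\kappa^{-\infty})$.

Since $F_\kappa\ol h=(F_\kappa h)^*$, we may pass to the real or the imaginary part of $h_1-h_2$. After normalization we obtain real functions $h$ such that, for large $\kappa$,
\[
\norm{h}_{L^2}=1,\qquad\norm{h}_{H^s}\le(\eps\kappa)^s,\qquad\norm{F_\kappa h}_{\HS}=O(\kappa^{-\infty}).
\]
By interpolation, $\nu_m(h)\lesssim\eps\kappa$, $\norm{h}_{L^\infty}\lesssim\kappa$ and $\norm{h}_{H^{-1/2}}\gtrsim\kappa^{-1/2}$.

Take $m_1=m$ and $m_2=m+c(\eps\kappa)^{-s}h$, where $c$ is small and independent of $\eps$. By \eqref{eq:taylor}, $\norm{S_1-S_2}\le C_\eps\kappa^{4-2s}=o(\kappa^{-s})$. This contradicts \eqref{eq:lip}. It also contradicts \eqref{eq:incr}, because $\norm{m_1-m_2}_{L^2}=c\eps^{-s}\kappa^{-s}$ and $\eps$ is arbitrary.
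\end{proof}

\subsection{Trapping media}

We construct a medium with a state that is trapped behind a barrier, and then change the norming constant of that state.

\begin{proof}[Proof of Theorem~\ref{thm:4}{\rm(b)}]
For a radial index put $t=\log|x|$ and $Q(t)=e^{2t}m(x)$. Separation of variables in degree $\ell$ leads to
\begin{equation}\label{eq:ode}
w''+(\kappa^2Q-\nu^2)w=0,\qquad\nu=\ell+\tfrac{n-2}{2}.
\end{equation}
Let $w$ be the real solution that is bounded as $t\to-\infty$, normalized by
\[
w=\cos\delta\,J_\nu(\kappa e^t)-\sin\delta\,Y_\nu(\kappa e^t),\qquad t\ge0 .
\]
Then $S_\kappa(m)$ acts on spherical harmonics of degree $\ell$ as multiplication by $e^{2i\delta}$. For two indices, the Wronskian $[w_1,w_2]=w_1w_2'-w_1'w_2$ satisfies
\begin{equation}\label{eq:wr}
\frac2\pi\sin(\delta_1-\delta_2)=[w_1,w_2](0)=\kappa^2\int(Q_1-Q_2)w_1w_2\,dt .
\end{equation}

\medskip\noindent\textbf{The media.}
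Let $U=[-5,-2]$ and $U_0=[-4,-3]$. Let $\Phi=0$ on $U_0$ and $\Phi(t)=\exp(-1/\dist(t,U_0))$ elsewhere. Set
\[
\phi=e^{-\kappa\Phi},\qquad\tau(t)=1+\int_{-5}^t\phi^2 .
\]
Choose cutoffs with values in $[0,1]$: $\chi\in C_c^\infty((-6,-1))$ equal to $1$ on $U$, and $\zeta\in C_c^\infty((-5,-2))$ equal to $1$ near $U_0$. For a parameter $\lambda\in[10,11]$ define
\[
Q_1=(1-\chi)e^{2t}+\chi\big(\lambda-\Phi'^2+\kappa^{-1}\Phi''\big),\qquad Q_2=Q_1+2\kappa^{-2}\zeta\,(\log\tau)'' .
\]
On $U$ the function $\phi$ solves \eqref{eq:ode} with $Q=Q_1$ and $\nu^2=\lambda\kappa^2$.

For all $j\ge1$ and $\eps>0$ we have $|\Phi^{(j)}|\le C_{j,\eps}\Phi^{1-\eps}$, and hence $|(\phi^2)^{(j)}|\le C_{j,\eps}\kappa^{j\eps}$. Also $|\Phi'|<1$. Thus the indices $m_j(x)=|x|^{-2}Q_j(\log|x|)$ are bounded from below and bounded in every $C^N$.

As $\kappa\to\infty$, $\tau$ converges uniformly to a function that equals $t+5$ on $U_0$. So $\kappa^2(m_2-m_1)$, which does not depend on $\lambda$, converges in distributions to a nonzero limit. This gives $\norm{m_1-m_2}_{H^{-N}}\ge c_N\kappa^{-2}$.

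\medskip\noindent\textbf{Choice of $\lambda$.}
We have $\partial_\lambda Q_j=\chi$, so \eqref{eq:wr} gives $\partial_\lambda\delta_j=\frac\pi2\kappa^2\int\chi w_j^2\,dt$. Each time $\delta_j$ increases by $\pi$, the value $w_j(0)$ passes through zero. By Sturm's theorem, $w_j$ then gains a zero in $(-6,0)$, unless a zero leaves at $-6$. The latter does not happen, since $w_j$ is a multiple of $J_\nu(\kappa e^t)$ near $-6$ for every $\lambda$.

The function $w_j$ has $O(\kappa)$ zeros in $(-6,0)$, uniformly in $\ell$. It follows that $\int_{10}^{11}\int\chi w_j^2\,dt\,d\lambda\lesssim1$. We sum over $j$ and $\ell$ with the weights $(1+\ell)^{-2}$, and find $\lambda$ such that
\begin{equation}\label{eq:nonres}
\int\chi\,(w_1^2+w_2^2)\,dt\lesssim(1+\ell)^2\qquad\text{for all $\ell$.}
\end{equation}

\medskip\noindent\textbf{Comparison of the phase shifts.}
Suppose first that $\nu\ge3\kappa$. Then $|J_\nu(\kappa e^t)|\le2^{-\nu}$ for $t\le0$, and $|Q_j-e^{2t}|\lesssim\chi$. Comparing each medium with the homogeneous one, \eqref{eq:wr} and \eqref{eq:nonres} give $|\sin\delta_j|\lesssim\kappa^2(1+\ell)2^{-\nu}\lesssim e^{-\kappa}$.

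Now let $\nu\le3\kappa$, so that $\lambda\kappa^2-\nu^2\ge\kappa^2$. By \eqref{eq:ode} and \eqref{eq:nonres}, $\norm{w_j}_{C^1(U)}\lesssim\kappa^3$. On $U$ define
\[
\tilde w=w_1-\frac{\phi}{\tau}\,\frac{[\phi,w_1]}{\nu^2-\lambda\kappa^2}.
\]
The last fraction is a primitive of $\phi w_1$. Differentiating twice, one obtains the double commutation identity \cite{GT96}
\[
\tilde w''+\big(\kappa^2Q_1+2(\log\tau)''-\nu^2\big)\tilde w=0 .
\]
Therefore $[\tilde w,w_2]'=2(1-\zeta)(\log\tau)''\tilde ww_2$.

Where $\zeta\ne1$, the functions $\phi$, $\phi'$ and $(\log\tau)''$ are $O(e^{-c\kappa})$. Hence $[\tilde w,w_2]$ is constant on $U$ up to $O(e^{-c\kappa})$, and at both ends of $U$ it differs from $[w_1,w_2]$ by $O(e^{-c\kappa})$. Since $Q_1=Q_2$ outside $U$, the Wronskian $[w_1,w_2]$ vanishes at the left end and equals $\frac2\pi\sin(\delta_1-\delta_2)$ at the right end.

In both cases $|e^{2i\delta_1}-e^{2i\delta_2}|=2|\sin(\delta_1-\delta_2)|\lesssim e^{-c\kappa}$, uniformly in $\ell$. After decreasing $c$, this gives $\norm{S_1-S_2}\le e^{-c\kappa}$.
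\end{proof}

\end{document}
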